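# Weak domination implies strong domination for log-concave vectors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a centered log-concave random vector. We prove that if the Laplace transform of a random vector $Y$ is at most that of $X$, then $Y$ is dominated by $116X$ in the convex order. No independence or unconditionality is assumed. It follows that, for symmetric $X$, the expectation of every norm of $X$ is given, up to a universal factor, by a formula built from order statistics and one-dimensional marginals. We also prove the generalized dual Sudakov conjecture of Mendelson, Milman and Paouris.

## 1. Introduction

For $a_1,\dots,a_N\in\mathbb R^n$ and $1\le \ell\le N$, consider the order-statistics seminorm of Gordon, Litvak, Schütt and Werner [GLSW],
$$\|x\|_{a,\ell}=\frac1\ell\sum_{k=1}^{\ell}k\text{-}\max_{i\le N}|\langle a_i,x\rangle| =\inf_{r>0}\Big[r+\frac1\ell\sum_{i=1}^N(|\langle a_i,x\rangle|-r)_+\Big].\tag{1}$$
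Alonso-Gutiérrez and Prochno [AP] studied it for independent log-concave $a_i$. Their key idea is that such an average of the largest values can be computed from one-dimensional marginals, by an Orlicz-type formula. This ties it to the floating and centroid bodies at level $\log(N/\ell)$.

We ask whether one-dimensional marginals control *every* norm of a log-concave vector in this way. This leads to two problems.

**Weak and strong domination.** Suppose that every marginal $\langle\theta,Y\rangle$ is dominated by $\langle\theta,X\rangle$. Must $\mathbb E\|Y\|\le C\,\mathbb E\|X\|$ hold for every norm? Oleszkiewicz asked this for Rademacher vectors, and Latała [L1] studied it in general. The main known cases have independent coordinates.

- For Gaussian $X$ it follows from the majorizing measure theorem [T1]. Van Handel [vH] obtained the convex-order form.
- For Rademacher $X$ it follows from Bednorz and Latała's solution of the Bernoulli conjecture [BL].
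- For independent coordinates with regularly growing moments, see [T2, LT]. The preprint [P1] treats suprema for independent coordinates with log-concave tails.

For general log-concave $X$, Zhang [Z] recently proved Latała's conjecture on weak and strong moments. That result compares $X$ with itself, rather than with an arbitrary weakly dominated $Y$.

**Dual Sudakov minoration.** Let $Z_p(\mu)$ be the body with support function $\theta\mapsto\|\langle\theta,X\rangle\|_p$, where $X\sim\mu$. Let $\mathcal N(A,B)$ be the least number of translates of $B$ that cover $A$. Mendelson, Milman and Paouris [MMP] conjectured that
$$\mathcal N\big(Z_p(\mu),\,C\,\mathbb E\|X\|_K\cdot K\big)\le e^{Cp}$$
for all symmetric log-concave $\mu$ and all symmetric convex bodies $K$. They proved this for ellipsoids and, up to logarithmic factors in the dimension, for cubes.

We settle both problems.

**Theorem 1.** *Let $X$ be a centered log-concave random vector in $\mathbb R^n$. Let $Y$ be any random vector with*
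$$\mathbb Ee^{\langle\theta,Y\rangle}\le \mathbb Ee^{\langle\theta,X\rangle}\qquad\text{for all }\theta\in\mathbb R^n.$$
*Then $\mathbb Ef(Y)\le \mathbb Ef(116X)$ for every convex $f:\mathbb R^n\to\mathbb R$.*

Suppose in particular that $X$ is symmetric and $\|\langle\theta,Y\rangle\|_p\le\|\langle\theta,X\rangle\|_p$ for all $\theta$ and all even $p$. Apply Theorem 1 to $Y$ times an independent random sign. This gives
$$\mathbb E\|Y\|^q\le116^q\,\mathbb E\|X\|^q$$
for every norm and every $q\ge1$.

Next, define the one-dimensional quantity
$$M_X(a,\ell)=\inf_{r>0}\Big[r+\frac1\ell\sum_{i=1}^N\mathbb E(|\langle a_i,X\rangle|-r)_+\Big].$$
By (1), $\mathbb E\|X\|_{a,\ell}\le M_X(a,\ell)$. This elementary bound accounts for all norms.

**Theorem 2.** *For every symmetric log-concave $X$ and every norm $\|\cdot\|$,*
$$\mathbb E\|X\|\le\inf\big\{M_X(a,\ell):\ \|x\|\le\|x\|_{a,\ell}\text{ for all }x\big\}\le116\,\mathbb E\|X\|.$$
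*The infimum runs over all $N$, $\ell$ and $a_1,\dots,a_N$.*

Finally, let $D_p(\mu)$ be the compact convex set of barycenters of probability measures $\beta\le e^p\mu$. Its support function is the average of the top $e^{-p}$ fraction of a marginal. It is thus the population analogue of the bodies in [AP].

**Theorem 3.** *Let $\mu$ be a log-concave probability measure, $K$ a symmetric convex body, and $p\ge1$. Then*
$$\mu(z+17K)\ge\tfrac14\,\mu(K)^{20}e^{-20p}\qquad\text{for all }z\in D_p(\mu).\tag{2}$$
*If $\mu$ is symmetric and $X\sim\mu$, then*
$$\mathcal N\big(Z_p(\mu),\,340\,\mathbb E\|X\|_K\cdot K\big)\le e^{36p}.\tag{3}$$

We have not optimized the constants. We do not prove the primal Sudakov conjecture of [L2]; for its unconditional case see [P2].

**Method and credit.** Optimizing over couplings with a fixed index law goes back to Fernique. Its information-theoretic form appears in the work of Liu [Liu]. Our inequality (10) adapts Zhang's argument [Z], which interpolates conditional laws and then resamples the index.

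There are two new steps. The first is a splitting theorem (Theorem 5), obtained by minimizing an entropy functional over decompositions of a *pair* of measures. The second is a flow (Section 6) that sums the resulting estimates over all scales with no logarithmic loss.

## 2. Preliminaries

Fix a log-concave probability measure $\mu$. It has exponential moments near the origin. We write $D(\cdot\|\cdot)$ for relative entropy, $I(\cdot\,;\cdot)$ for mutual information, and
$$H(\nu)=D(\nu\|\mu),\qquad \bar\nu=\int x\,d\nu,\qquad \Lambda_\nu(\theta)=\log\int e^{\langle\theta,x\rangle}d\nu.$$
For a random vector $Z$, $H(Z)$ and $\Lambda_Z$ refer to its law.

We use data processing and the Gibbs inequality
$$\int g\,d\nu\le D(\nu\|\nu')+\log\int e^g\,d\nu'.\tag{4}$$
We also use the chain rule: if $\mathbb P(L=i)=\rho_i$ and $Z$ has law $\zeta_i$ given $L=i$, then
$$\sum_i\rho_iH(\zeta_i)=H(Z)+I(L;Z).\tag{5}$$

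The main external input is displacement convexity of relative entropy [Mc; AGS, §9.4]. If $\alpha,\beta$ are compactly supported probability measures with finite $H$, there is a coupling $X\sim\alpha$, $W\sim\beta$ such that
$$H\big((1-s)X+sW\big)\le(1-s)H(\alpha)+sH(\beta),\qquad 0\le s\le1.\tag{6}$$

For a probability measure $\rho$ of bounded support, define the maximal covariance
$$\mathcal R(\nu,\rho)=\sup\{\mathbb E\langle T,X-\bar\nu\rangle:\ X\sim\nu,\ T\sim\rho\}.$$
For a finite mixture $\nu=\sum_kw_k\nu_k$ we have
$$\sum_kw_k\mathcal R(\nu_k,\rho)\le\mathcal R(\nu,\rho).\tag{7}$$
To see this, mix the couplings and use $\sum_kw_k\langle\bar\rho,\bar\nu_k\rangle=\langle\bar\rho,\bar\nu\rangle$.

We need some standard facts about entropically regularized couplings. Fix positive weights $\rho_1,\dots,\rho_d$ with sum one. For $v,v'\in(\mathbb R^n)^d$ put $\langle v,v'\rangle_\rho=\sum_i\rho_i\langle v_i,v'_i\rangle$. For $\nu$ with all moments finite, define
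$$\Phi_\nu(v)=\sup\big\{\mathbb E\langle v_L,X-\bar\nu\rangle-I(L;X):\ X\sim\nu,\ \mathbb P(L=i)=\rho_i\big\}.$$
The independent coupling shows that $\Phi_\nu\ge0$.

**Lemma 4.** *The supremum is attained when $X$ has law $h_i\nu$ given $L=i$, where*
$$h_i(x)=\frac{e^{\langle v_i,x-\bar\nu\rangle-b_i}}{\sum_j\rho_je^{\langle v_j,x-\bar\nu\rangle-b_j}}$$
*and $b=b(v)$ is smooth. Let $I_\nu(v)$ be the mutual information of this coupling, and let $\bar x_i=\int(x-\bar\nu)h_i\,d\nu$. Then*
$$d\Phi_\nu(v)[v']=\langle v',\bar x\rangle_\rho,\qquad I_\nu(v)=\langle v,\bar x\rangle_\rho-\Phi_\nu(v).\tag{8}$$
*Suppose further that $\rho=\sum_i\rho_i\delta_{t_i}$, and that $|\langle t_i,x-\bar\nu\rangle|\le A$ for all $i$ and $\nu$-almost all $x$. Then, with $t=(t_i)$, for every $\lambda_0>0$,*
$$\mathcal R(\nu,\rho)-\frac{\lambda_0A^2}{2}\le\int_{\lambda_0}^\infty I_\nu(\lambda t)\frac{d\lambda}{\lambda^2}\le\mathcal R(\nu,\rho).\tag{9}$$

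*Proof.* Consider
$$G(v,b)=\int\log\sum_i\rho_ie^{\langle v_i,x-\bar\nu\rangle-b_i}\,d\nu+\sum_i\rho_ib_i.$$
This smooth function is unchanged when a constant is added to all the $b_i$. On the hyperplane $\sum_i\rho_ib_i=0$ it is coercive in $b$ and has positive definite Hessian. So it has a unique minimizer $b(v)$ there, which is smooth by the implicit function theorem.

The first-order conditions say that $\int h_i\,d\nu=1$. Since also $\sum_i\rho_ih_i=1$, the $h_i$ define an admissible coupling. Apply (4) to the conditional law of $L$ given $X$. It shows that every admissible coupling has value at most $G(v,b(v))$, with equality for this one. Hence $\Phi_\nu(v)=G(v,b(v))$, and (8) follows.

Put $\varphi(\lambda)=\Phi_\nu(\lambda t)$. By (8), $(\varphi/\lambda)'=I_\nu(\lambda t)/\lambda^2$. Since $0\le I(L;X)\le\log d$, we have $\varphi(\lambda)/\lambda\to\mathcal R(\nu,\rho)$ as $\lambda\to\infty$. Jensen's inequality and Hoeffding's lemma give
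$$0\le\varphi(\lambda)\le G(\lambda t,0)\le\lambda^2A^2/2.$$
This proves (9). ∎

## 3. The splitting theorem

A *splitting* of a pair $(\alpha,\beta)$ is a finite family $(w_k,\alpha_k,\beta_k)$ of positive weights and probability measures with
$$\alpha=\sum_kw_k\alpha_k,\qquad\beta=\sum_kw_k\beta_k.$$
The next theorem cuts $\beta$, at a controlled entropy cost, into pieces that are at most four times as spread out as the corresponding pieces of $\alpha$.

**Theorem 5.** *Let $\alpha,\beta$ be compactly supported probability measures with finite $H$. Let $B$ be a Euclidean ball and $\varepsilon>0$. There is a splitting such that*
$$\sum_kw_k\big(H(\alpha_k)+H(\beta_k)\big)\le10\big(H(\alpha)+H(\beta)\big)$$
*and, for all probability measures $\rho^k$ supported in $B$,*
$$\sum_kw_k\mathcal R(\beta_k,\rho^k)\le4\sum_kw_k\mathcal R(\alpha_k,\rho^k)+\varepsilon.$$

*Proof.* Let $\Pi(\alpha,\beta)$ be the infimum of $H\big(\frac{X+W}2\big)$ over all couplings of $X\sim\alpha$ and $W\sim\beta$. Set
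$$\mathcal J(\alpha,\beta)=\tfrac59\big(H(\alpha)+H(\beta)\big)-\Pi(\alpha,\beta).$$
By (6) and $\Pi\ge0$,
$$\tfrac1{18}\big(H(\alpha)+H(\beta)\big)\le\mathcal J(\alpha,\beta)\le\tfrac59\big(H(\alpha)+H(\beta)\big).$$

**Step 1: one refinement.** Fix $\rho=\sum_i\rho_i\delta_{t_i}$ and $\lambda>0$. Let $(\alpha^i)$ be the optimal conditional laws for $\Phi_\alpha(2\lambda t)$, and let $(\beta^i)$ be those for $\Phi_\beta(\lambda t)$. Put
$$a=I_\alpha(2\lambda t),\qquad c=I_\beta(\lambda t).$$
Draw $L$ with weights $\rho_i$. Given $L=i$, let $(X,W)$ be an arbitrary coupling of $\alpha^i$ and $\beta^i$. Put $Z=(X+W)/2$ and $\eta=I(L;Z)$. We claim that
$$\eta\ge\frac{a+2c}{3}.\tag{10}$$

Draw $L'$ from the conditional law of $L$ given $Z$, conditionally independently of $(L,X,W)$. Then $(L',Z)$ has the same law as $(L,Z)$. By data processing, $I(L';X)\le\eta$ and $I(L';W)\le\eta$. Optimality of the original couplings therefore gives
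$$2\lambda\,\mathbb E\langle t_{L'},X\rangle-\eta\le2\lambda\,\mathbb E\langle t_L,X\rangle-a,$$
$$\lambda\,\mathbb E\langle t_{L'},W\rangle-\eta\le\lambda\,\mathbb E\langle t_L,W\rangle-c.$$
Add the first inequality to twice the second. The expectations cancel, because $\mathbb E\langle t_{L'},Z\rangle=\mathbb E\langle t_L,Z\rangle$. This proves (10).

Apply (5) to $Z$ and take the infimum over the conditional couplings. We obtain
$$\sum_i\rho_i\Pi(\alpha^i,\beta^i)\ge\Pi(\alpha,\beta)+\frac{a+2c}3.$$
By (5), the average of $H(\alpha^i)+H(\beta^i)$ equals $H(\alpha)+H(\beta)+a+c$. Hence
$$\sum_i\rho_i\mathcal J(\alpha^i,\beta^i)\le\mathcal J(\alpha,\beta)+\frac{2a-c}{9}.\tag{11}$$

**Step 2: a nearly optimal splitting.** Choose $A$ with $|\langle t,x-x'\rangle|\le A$ whenever $t\in B$ and $x,x'$ lie in the convex hull of the two supports. Choose $\lambda_0>0$, and then $\delta>0$, so that
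$$\lambda_0A^2/2+9\delta/\lambda_0\le\varepsilon.$$

Take a splitting whose value $\sum_kw_k\mathcal J(\alpha_k,\beta_k)$ is within $\delta$ of the infimum over all splittings, and is at most $\mathcal J(\alpha,\beta)$. The two bounds on $\mathcal J$ give the first assertion.

Suppose that each $\rho^k$ is finitely supported, with list of atoms $t^k$. For $\lambda>0$, refine each pair $(\alpha_k,\beta_k)$ by Step 1, using $\rho^k$. The value cannot decrease by more than $\delta$. So (11) yields
$$\sum_kw_kI_{\beta_k}(\lambda t^k)\le2\sum_kw_kI_{\alpha_k}(2\lambda t^k)+9\delta.$$
Integrate against $d\lambda/\lambda^2$ over $[\lambda_0,\infty)$ and use (9). The substitution $s=2\lambda$ contributes another factor of $2$ on the right. Thus
$$\sum_kw_k\mathcal R(\beta_k,\rho^k)-\frac{\lambda_0A^2}2\le4\sum_kw_k\mathcal R(\alpha_k,\rho^k)+\frac{9\delta}{\lambda_0}.$$

The splitting does not depend on the $\rho^k$. Moving the points of $\rho$ by at most $\kappa$ changes $\mathcal R(\nu,\rho)$ by at most $\kappa\int|x-\bar\nu|\,d\nu$. The case of general $\rho^k$ follows by discretization. ∎

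## 4. Proof of Theorem 3

**The shift inequality.** We may assume $\mu(K)>0$. Let $\alpha=\mu(\,\cdot\mid K)$, so that $H(\alpha)=\log(1/\mu(K))$.

Fix $z\in D_p(\mu)$ and $0<\varepsilon\le1/4$. Condition a measure representing $z$ on a large ball. This gives a compactly supported $\beta$ with
$$H(\beta)\le p+\varepsilon,\qquad \|\bar\beta-z\|_K\le1/2.$$
Apply Theorem 5 with $B\supset K^\circ$, and put $r_k=\int\|x-\bar\beta_k\|_K\,d\beta_k$.

For $W\sim\beta_k$, choose measurably $T\in K^\circ$ with $\langle T,W-\bar\beta_k\rangle=\|W-\bar\beta_k\|_K$. Let $\rho^k$ be the law of $T$. Then $\mathcal R(\beta_k,\rho^k)\ge r_k$. Also $\mathcal R(\alpha_k,\rho^k)\le2$, since $\alpha_k$ is supported in $K$. Therefore
$$\sum_kw_kr_k\le8+\varepsilon.$$

Let $A_k=\bar\beta_k+2r_kK$. Markov's inequality gives $\beta_k(A_k)\ge1/2$. Data processing for the indicator of $A_k$ then gives
$$H(\beta_k)\ge\tfrac12\log\frac1{\mu(A_k)}-\log2.$$
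Moreover, $\sum_kw_kA_k\subset\bar\beta+\frac{33}2K\subset z+17K$. By log-concavity,
$$\log\frac1{\mu(z+17K)}\le\sum_kw_k\big(2H(\beta_k)+\log4\big)\le20\Big(\log\frac1{\mu(K)}+p+\varepsilon\Big)+\log4.$$
Letting $\varepsilon\to0$ proves (2).

**The covering estimate.** Let $\mu$ be symmetric. In the spirit of [AP], we first compare averages of the largest values with moments:
$$Z_p(\mu)\subset5D_p(\mu).\tag{12}$$
Let $\xi=\langle\theta,X\rangle$ be a nonzero marginal, and choose $s>0$ with $\mathbb P(\xi\ge s)=e^{-p}$. Conditioning on this event shows that the support function of $D_p(\mu)$ at $\theta$ is at least $s$.

The function $r\mapsto\mathbb P(|\xi|\ge r)$ is log-concave on $[0,\infty)$. It equals $1$ at $0$, and it equals $2e^{-p}\le e^{-0.3p}$ at $s$. Hence $\mathbb P(|\xi|\ge rs)\le e^{-0.3pr}$ for $r\ge1$. Comparison with an exponential variable gives
$$\|\xi\|_p\le s\Big(1+\frac{\Gamma(p+1)^{1/p}}{0.3p}\Big)\le5s,$$
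which proves (12).

Put $m=\mathbb E\|X\|_K$; we may assume $m>0$. Since $\mu(2mK)\ge1/2$, inequality (2) gives
$$\mu(z+34mK)\ge2^{-22}e^{-20p}\ge e^{-36p}\qquad(z\in D_p(\mu)).$$
Points at mutual $K$-distance greater than $68m$ give disjoint such translates. So a maximal set of such points in $D_p(\mu)$ has at most $e^{36p}$ elements, and $\mathcal N(D_p(\mu),68mK)\le e^{36p}$. Together with (12), this proves (3). ∎

## 5. A gradient inequality

The next inequality replaces Gaussian integration by parts.

**Proposition 6.** *Let $g$ be smooth, concave, Lipschitz and bounded above, and suppose that $\alpha=e^g\mu$ is a probability measure. Put*
$$u=\int\nabla g\,d\alpha,\qquad q=\int\langle\nabla g(x),x\rangle\,d\alpha.$$
*Then $\langle u,\bar\alpha\rangle\ge q$, and*
$$10\Lambda_\mu(u/10)\le4\langle u,\bar\alpha\rangle-3q+9H(\alpha).\tag{13}$$

*Proof.* Let $\rho$ be the image of $\alpha$ under $-\nabla g$. Every coupling of $\rho$ and $\alpha$ can be written as $(-\nabla g(X'),X)$ with $X,X'\sim\alpha$. Concavity gives
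$$\mathbb E\langle-\nabla g(X'),X-X'\rangle\le\mathbb Eg(X')-\mathbb Eg(X)=0.$$
Thus $X'=X$ is optimal, and
$$0\le\mathcal R(\alpha,\rho)=\langle u,\bar\alpha\rangle-q.\tag{14}$$

Assume first that $\mu$ is compactly supported. Let $\gamma$ have finite $H$, and couple $X\sim\alpha$ with $W\sim\gamma$ as in (6). By (4) and (6),
$$\mathbb Eg\big((1-s)X+sW\big)\le(1-s)H(\alpha)+sH(\gamma).$$
Equality holds at $s=0$. Differentiating there gives
$$\mathbb E\langle\nabla g(X),W\rangle-q\le H(\gamma)-H(\alpha).$$
By the definition of $\mathcal R$, we have $\mathbb E\langle\nabla g(X),W\rangle\ge\langle u,\bar\gamma\rangle-\mathcal R(\gamma,\rho)$. Consequently,
$$\langle u,\bar\gamma\rangle\le q+\mathcal R(\gamma,\rho)+H(\gamma)-H(\alpha).\tag{15}$$

Let $\beta$ be the probability measure proportional to $e^{\langle u,x\rangle/10}\mu$. Split $(\alpha,\beta)$ by Theorem 5, with $B$ containing the support of $\rho$, and take all $\rho^k=\rho$. Apply (15) to each $\beta_k$ and average. Using (7) and letting $\varepsilon\to0$, we get
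$$\langle u,\bar\beta\rangle\le q+4\mathcal R(\alpha,\rho)+10H(\beta)+9H(\alpha).$$
Since $\langle u,\bar\beta\rangle-10H(\beta)=10\Lambda_\mu(u/10)$, identity (14) gives (13).

For general $\mu$, let $\mu_R$ be its conditioning on the ball of radius $R$. Apply (13) to $\mu_R$ and $g-\log\int e^g\,d\mu_R$, and let $R\to\infty$. The vector $u$ and the right-hand side converge by dominated convergence. Fatou's lemma handles the left-hand side. ∎

## 6. Proof of Theorem 1

Let $\mu$ be the law of $X$. Let $L_0$ be an index coupled with $Y$, with $\mathbb P(L_0=i)=\rho_i>0$ for $i\le d$. Let $t_1,\dots,t_d\in\mathbb R^n$ be distinct, and put $\rho=\sum_i\rho_i\delta_{t_i}$. We will prove
$$\mathbb E\langle t_{L_0},Y\rangle\le116\,\mathcal R(\mu,\rho).\tag{16}$$

This suffices. Indeed, let $f(x)=\max_i(\langle t_i,x\rangle+c_i)$. Let $L_0$ be a maximizing index at $Y$, discarding indices of probability zero. Then
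$$\mathbb Ef(Y)\le116\,\mathcal R(\mu,\rho)+\sum_i\rho_ic_i\le\mathbb Ef(116X).$$
Every convex function on $\mathbb R^n$ is an increasing limit of such functions, and $X$ and $Y$ are integrable. Monotone convergence then gives the theorem.

**Step 1: the resampling operator.** For $v\in(\mathbb R^n)^d$, take $h_i$, $\bar x_i$ and $I=I_\mu(v)$ from Lemma 4. Define
$$P(v)_{ij}=\rho_j\int h_ih_j\,d\mu.$$
This is the transition matrix of the chain $L\to X\to L'$ in which both steps use the optimal coupling. It is stochastic and reversible with respect to $(\rho_i)$. It is therefore a self-adjoint contraction for $\langle\cdot,\cdot\rangle_\rho$. It depends smoothly on $v$.

The functions $g_i=\log h_i$ satisfy the hypotheses of Proposition 6, and
$$\nabla g_i=v_i-\sum_j\rho_jh_jv_j.$$
The corresponding vectors $u_i$ are thus the entries of $u=v-P(v)v$. Since $\sum_i\rho_ih_i\nabla g_i=0$, the corresponding numbers $q_i$ satisfy $\sum_i\rho_iq_i=0$.

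Put $\mathcal D=\langle u,\bar x\rangle_\rho$. Averaging Proposition 6 over $i$ gives
$$\mathcal D\ge0,\qquad10\sum_i\rho_i\Lambda_\mu(u_i/10)\le4\mathcal D+9I.\tag{17}$$

**Step 2: the flow.** Fix $\lambda_0>0$ and set $\lambda_s=\lambda_0e^{-s/2}$. Solve
$$\dot\theta_s=(P_s-\mathrm{Id})\theta_s,\qquad P_s=P(\lambda_s\theta_s),\qquad\theta_0=(t_i)_{i\le d}.$$
Because $P_s$ is a contraction, $\langle\theta_s,\theta_s\rangle_\rho$ is nonincreasing. The solution therefore exists for all $s\ge0$ and is bounded.

Evaluate the quantities of Step 1 at $v_s=\lambda_s\theta_s$, and mark them with the subscript $s$. Then $\dot v_s=-u_s-v_s/2$. By (8),
$$\frac d{ds}\,\frac{\Phi_\mu(v_s)}{\lambda_s}=-\frac{\mathcal D_s+I_s/2}{\lambda_s}.$$
Since $\Phi_\mu\ge0$ and $\Phi_\mu(v_0)/\lambda_0\le\mathcal R(\mu,\rho)$, we obtain
$$\int_0^\infty\frac{\mathcal D_s+I_s/2}{\lambda_s}\,ds\le\mathcal R(\mu,\rho).\tag{18}$$

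**Step 3: the information retained about $Y$.** Let $\nu$ be the law of $Y$, and let $\nu_{0,i}$ be its law given $L_0=i$. Evolve this family of conditional laws by the same matrices:
$$\dot\nu_s=(P_s-\mathrm{Id})\nu_s.$$
The solution operator is a stochastic matrix preserving $(\rho_i)$. Hence the $\nu_{s,i}$ are probability measures, and $\sum_i\rho_i\nu_{s,i}=\nu$. Put
$$J_s=\sum_i\rho_iD(\nu_{s,i}\|\nu),\qquad\text{so that }J_0\le\log d.$$
Variation of constants gives
$$\nu_s=e^{-s}\nu_0+\int_0^se^{-(s-r)}P_r\nu_r\,dr.$$

By reversibility, $P_r\nu_r$ is the family of conditional laws of $Y$ given $L'$ in a Markov chain $Y\to L\to X\to L'$ with $I(L;X)=I_r$. Data processing gives $I(Y;L')\le I_r$. By convexity of relative entropy,
$$J_s\le e^{-s}\log d+\int_0^se^{-(s-r)}I_r\,dr.$$
Divide by $\lambda_s$ and integrate:
$$\int_0^\infty\frac{J_s}{\lambda_s}\,ds\le\frac{2\log d}{\lambda_0}+2\int_0^\infty\frac{I_s}{\lambda_s}\,ds<\infty.\tag{19}$$
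In particular, $\liminf_{s\to\infty}J_s=0$.

**Step 4: the covariance.** Let $y_{s,i}$ be the barycenter of $\nu_{s,i}$, and put $V_s=\langle\theta_s,y_s\rangle_\rho$. Then $V_0=\mathbb E\langle t_{L_0},Y\rangle$.

Both $\theta_s$ and $y_s$ evolve by the self-adjoint operator $P_s-\mathrm{Id}$. Therefore
$$-\dot V_s=\frac2{\lambda_s}\langle u_s,y_s\rangle_\rho.$$
By (4), the hypothesis $\Lambda_Y\le\Lambda_\mu$, and (17),
$$\langle u_s,y_s\rangle_\rho\le10\sum_i\rho_i\Lambda_Y(u_{s,i}/10)+10J_s\le4\mathcal D_s+9I_s+10J_s.$$
Integrate, using (19) and then (18). For every $S>0$,
$$V_0-V_S\le2\int_0^\infty\frac{4\mathcal D_s+29I_s}{\lambda_s}\,ds+\frac{40\log d}{\lambda_0}\le116\,\mathcal R(\mu,\rho)+\frac{40\log d}{\lambda_0}.\tag{20}$$

It remains to bound $V_S$. For $\kappa>0$, inequality (4) gives
$$V_S\le\frac1\kappa\Big(\sum_i\rho_i\Lambda_\mu(\kappa\theta_{S,i})+J_S\Big).$$
The measure $\mu$ is centered and $\theta_S$ is bounded, so the sum is $O(\kappa^2)$ as $\kappa\to0$, uniformly in $S$. Since $\liminf J_S=0$, it follows that $\liminf V_S\le0$. Use this in (20) and let $\lambda_0\to\infty$. This proves (16). ∎

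## 7. Proof of Theorem 2

The left inequality follows from (1). For the right one, put $m=116\,\mathbb E\|X\|$ and fix $\varepsilon>0$. Let $\mathcal C$ be the convex cone of finite sums
$$g(x)=\sum_iw_i(|\langle\theta_i,x\rangle|-1)_+,\qquad w_i\ge0.$$

Choose $A$ with $\|x\|\le A\|x\|_\infty$ for all $x$. For large $R$, the function $g_0(x)=2A\sum_j(|x_j|-R)_+$ belongs to $\mathcal C$ and satisfies $\mathbb Eg_0(X)\le\varepsilon$. Outside the cube $Q=[-2R,2R]^n$ we have $g_0(x)\ge\|x\|$.

The probability measures on $Q$ form a weakly compact convex set. The minimax theorem gives
$$\inf_{g\in\mathcal C}\Big[\max_{x\in Q}\big(\|x\|-g(x)\big)+\mathbb Eg(X)\Big]=\sup_Y\,\inf_{g\in\mathcal C}\big[\mathbb E\|Y\|-\mathbb Eg(Y)+\mathbb Eg(X)\big],\tag{21}$$
where $Y$ runs over random vectors with values in $Q$.

The inner infimum is $-\infty$ unless $\mathbb Eg(Y)\le\mathbb Eg(X)$ for all $g\in\mathcal C$. In that case it equals $\mathbb E\|Y\|$. Moreover, the identity
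$$\cosh t-1=\int_0^\infty(|t|-s)_+\cosh s\,ds$$
then shows that $\mathbb E\cosh\langle\theta,Y\rangle\le\mathbb E\cosh\langle\theta,X\rangle$ for all $\theta$. Theorem 1, applied to $Y$ times an independent random sign, gives $\mathbb E\|Y\|\le m$. So both sides of (21) are at most $m$.

Add $g_0$ to a near-minimizer of the left side. We obtain $g\in\mathcal C$ and $r>0$ such that
$$\|x\|\le r+g(x)\quad(x\in\mathbb R^n),\qquad r+\mathbb Eg(X)\le m+3\varepsilon.$$
Write $g(x)=\sum_i(w_i/r)(|\langle r\theta_i,x\rangle|-r)_+$. Increase the coefficients $w_i/r$ to rationals $n_i/\ell$, raising $\mathbb Eg(X)$ by at most $\varepsilon$. List each vector $r\theta_i$ exactly $n_i$ times, and add zero vectors so that the list $a_1,\dots,a_N$ has $N\ge\ell$. Then $M_X(a,\ell)\le m+4\varepsilon$, and
$$\|x\|\le r+\frac1\ell\sum_{i=1}^N(|\langle a_i,x\rangle|-r)_+\qquad(x\in\mathbb R^n).$$
Rescaling $x$ shows that this inequality holds with any positive number in place of $r$. By (1), $\|x\|\le\|x\|_{a,\ell}$ for all $x$. Letting $\varepsilon\to0$ completes the proof. ∎
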